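# Explicit semistable reduction of arbitrary covers of the projective line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bouw and Wewers described the semistable reduction of $y^n=f(x)$ at primes $p\nmid n$, and from it the local $L$-factor and the conductor exponent. We remove both the condition $p\nmid n$ and the condition that the curve be superelliptic. To any cover $Y\to\mathbb P^1$ we attach one polynomial in three variables. It does not depend on the prime, and its degree is polynomially bounded in the genus and the degree of the cover. At every prime it yields a semistable model, a field of definition of this model, and the Galois action on it.

## 1. Introduction

Throughout, $K$ is a field of characteristic $0$ and $Y/K$ is a smooth, projective, geometrically connected curve of genus $g\ge1$. We fix a morphism $\phi:Y\to\mathbb P^1$ of degree $n\geq 1$, given by a rational function $x$.

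### 1.1. Known results

Let $K/\mathbb Q_p$ be finite. The problem is to find a Galois extension $L/K$, a semistable model of $Y_L$, and the action of $\operatorname{Gal}(L/K)$ on its special fibre. In principle one can adjoin the $\ell^{2g}$ points of $\operatorname{Jac}(Y)[\ell]$, for a prime $\ell\neq 2,p$, and then resolve singularities [DM]. Direct descriptions are known in the following cases.

* **Monodromy group of order prime to $p$.** It suffices to separate the branch points [LL]. Bouw and Wewers [BW] made this explicit for $y^n=f(x)$ with $p\nmid n$. See [DDMM] and [He] for later developments.
* **Degree $n=p$.** The branch points no longer suffice. For cyclic covers with equidistant branch points, Matignon [Ma] and Lehr–Matignon [LM] found a *monodromy polynomial* whose roots locate the missing components. See [AW] for general $p$-cyclic covers, and [FY], [GP] for $p=2$. Ossen [Os] treats all covers of degree $p$.
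* **Special families**, such as Fermat curves [CM].
* **Plane quartics with non-hyperelliptic reduction**, at all primes, by Schwegele, Stern and Wewers [SSW].

The paper [SSW], from June 2026, lists the first two cases as the classes of covers with practical algorithms. It names plane quartics at $p=2$ as the simplest case outside them, and its own method fails there when the reduction is hyperelliptic.

The results below apply to every cover and every prime.

### 1.2. New results

A *pole function* at a point $P$ of $Y$ is a nonzero rational function that is regular outside $P$ and vanishes at some point of $\phi^{-1}(\infty)$.

**Definition.** A nonzero polynomial $M\in K[X,T,Z]$ is a *locator* for $\phi$ if, for every algebraically closed field $C\supseteq K$ and all but finitely many $P\in Y(C)$, there is a pole function $h_P$ at $P$ such that
$$M\bigl(x(P),\;x-x(P),\;h_P\bigr)=0\quad\text{in }C(Y).\tag{1}$$

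No valuation occurs in this definition.

**Theorem 1.**

(a) *Every $\phi$ has a locator of degree at most $4\nu ng(g+1)$ in $(X,T)$ and of degree $\nu n^2$ in $Z$. Here $\nu\le n$ is the degree of any closed point above $\infty$.*

(b) *Let $Y$ be given by $y^n=f(x)$, with $f\in K[x]$ of degree $d$. Put*
$$e_i=\lfloor id/n\rfloor,\qquad m=1+\sum_{i=1}^{n-1}e_i,\qquad \rho=\bigl(f(X+T)/f(X)\bigr)^{1/n}\in 1+TK(X)[[T]].$$
*There are $R_0,\dots,R_{n-1}\in K[X,T]$, not all zero, with*
$$\deg_TR_i<m-e_i,\qquad R_i\rho^i\equiv R_0 \pmod{T^m}.$$
*For any such polynomials, the following resultant is a locator:*
$$M=\operatorname{Res}_V\Bigl(f(X)V^n-f(X+T),\;\;T^mZ-\sum_{i=0}^{n-1}R_iV^i\Bigr).$$

Fix a locator and write it as $M=\sum_{j,l}c_{jl}(X)T^jZ^l$. Let $S\subset\bar K$ be a finite Galois-stable set with $|S|\ge2$ that contains the roots of all the nonzero $c_{jl}$. This set takes over the role of the branch locus.

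Now let $C\supseteq\bar K$ be algebraically closed and complete for a nontrivial non-archimedean absolute value. Write $\mathcal O_C$ for its valuation ring and $k$ for its residue field. For $a\in S$ expand
$$M(a+X,T,Z)=\sum m_{ijl}X^iT^jZ^l .$$
Call $r>0$ *critical at $a$* if, for some $s>0$, the points $(i+j,\,l)$ of the terms maximizing $|m_{ijl}|\,r^{i+j}s^l$ do not lie on one line.

The critical radii are explicit. Take three maximal terms with coefficients $m_1,m_2,m_3$ and non-collinear points $(d_1,l_1)$, $(d_2,l_2)$, $(d_3,l_3)$. Eliminating $s$ gives $r=|b|$, where
$$b^{\delta}\,m_1^{l_2-l_3}m_2^{l_3-l_1}m_3^{l_1-l_2}=1,\qquad \delta=d_1(l_2-l_3)+d_2(l_3-l_1)+d_3(l_1-l_2)\ne0.\tag{2}$$
In particular there are finitely many critical radii. Define a finite set of closed discs by
$$\Sigma=\bigl\{D(a,r):\ a\in S,\ \text{and $r$ is critical at $a$ or } r=|a-a'| \text{ with } a'\in S\smallsetminus\{a\}\bigr\}.$$
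Let $\mathcal X_C$ be the semistable model of $\mathbb P^1_C$ whose components correspond to the discs in $\Sigma$.

**Theorem 2.** *The map $\phi$ extends to a finite morphism $\mathcal Y_C\to\mathcal X_C$ from a semistable model $\mathcal Y_C$ of $Y_C$. In other words, the normalization of $\mathcal X_C$ in $C(Y)$ is semistable.*

Next let $K/\mathbb Q_p$ be finite and $C=\mathbb C_p$. A *free class* of $\xi=D(a,r)\in\Sigma$ is an open disc of radius $r$ in $\xi$ that contains no point of $S$. For each $\xi\in\Sigma$ choose finite subsets $A_\xi,B_\xi$ of $\bar K$ as follows.

* The set $A_\xi$ is nonempty, its points lie in free classes of $\xi$, and $A=\bigcup_\xi A_\xi$ is Galois-stable.
* The set $B_\xi$ has more than $(2g+1)n|A_\xi|$ points. They lie in distinct free classes of $\xi$ that do not meet $A_\xi$.

All these points can be taken of the form $a+\zeta b$, with $a\in S\cap\xi$, $|b|=r$, and $\zeta$ a root of unity of order prime to $p$. Put $B=\bigcup_\xi B_\xi$ and $D=(2g+1)\phi^*A$.

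**Theorem 3.** *Let $L/K$ be a finite Galois extension, with group $\Gamma$, over which all points of $\phi^{-1}(B)$ are rational. Then*
$$\Lambda=\bigl\{h\in H^0(Y_L,\mathcal O(D)):\ |h(P)|\le1\text{ for all }P\in\phi^{-1}(B)\bigr\}$$
*is a $\Gamma$-stable $\mathcal O_L$-lattice. The closure $\mathcal Y$ of $Y_L$ in $\mathbb P(\Lambda)=\operatorname{Proj}\operatorname{Sym}\Lambda$ is a semistable model of $Y_L$, and $\mathcal Y\otimes\mathcal O_C=\mathcal Y_C$. The action of $\Gamma$ on $\Lambda$ induces an action on $\mathcal Y$ extending the one on $Y_L$.*

The special fibre $\bar Y$ of $\mathcal Y$ and its Galois action are therefore obtained by linear algebra over $\mathcal O_L$. One reduces modulo the maximal ideal the kernel of $\operatorname{Sym}^e\Lambda\to L(Y)$ in each degree $e$, and the matrices of $\Gamma$ on $\Lambda$.

The model $\mathcal Y$ is quasi-stable in the sense of [BW]. For $g\ge2$, Corollary 2.5 and Theorem 2.9 of [BW] then give
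$$L(Y/K,s)^{-1}=\det\bigl(1-q^{-s}\mathrm{Frob}_q\mid H\bigr),\qquad H=H^1_{\text{ét}}\bigl((\bar Y/\Gamma)_k,\mathbb Q_\ell\bigr),$$
$$f_{Y/K}=2g-\dim H+\sum_{i\ge1}\frac{|\Gamma_i|}{|\Gamma_0|}\bigl(2g-2p_a(\bar Y/\Gamma_i)\bigr).$$
Here $q$ is the size of the residue field of $K$, and the $\Gamma_i$ are the ramification groups in lower numbering.

Since $M$ does not depend on the prime, there is also a global consequence.

**Corollary 4.** *Let $K$ be a number field and $g\ge2$. There is an explicit Galois-stable set $\mathcal P\subset Y(\bar K)$, of cardinality bounded by a fixed polynomial in $g$, such that $Y$ has semistable reduction at every finite place of $K(\mathcal P)$.*

The torsion criterion, by comparison, uses exponentially many points of the Jacobian.

### 1.3. Method and scope

Expanding around a moving point to obtain a polynomial that locates components is an idea of [Ma] and [LM], also used in [Os]. The new ingredient is the use of functions whose only pole is the moving point. Their reductions can be controlled even where the cover reduces inseparably.

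We use the semistable reduction theorem; we do not reprove it. The model and the field $L$ are not minimal in general. The polynomial bounds concern $M$ and $\mathcal P$, not $[L:K]$, and we make no claim about running time.

## 2. Proof of Theorem 1

**(a)** Let $Q\in\phi^{-1}(\infty)$ be defined over a field $K'$ of degree $\nu$ over $K$. On $Y\times Y$ over $K'$, let $\Delta$ be the diagonal, and put
$$F_1=\{Q\}\times Y,\qquad F_2=Y\times\{Q\},\qquad G=2g\Delta+4g^2F_1-F_2 .$$
The canonical class $\kappa$ is numerically equivalent to $(2g-2)(F_1+F_2)$, and $\Delta^2=2-2g$. Hence
$$G^2=8g^3-4g,\qquad G\cdot\kappa=8g^3-10g+2,\qquad (\kappa-G)\cdot F_1=-1 .$$
Since $F_1$ is nef, the last equality gives $h^2(G)=0$. By Riemann–Roch,
$$h^0(G)\ge(g-1)^2+\tfrac12(G^2-G\cdot\kappa)=g^2+g>0 .$$
Choose a nonzero function $h$ with $\operatorname{div}h\ge-G$. For all but finitely many $P$, its restriction $h_P$ to $\{P\}\times Y$ is nonzero and satisfies $\operatorname{div}h_P\ge Q-2gP$. So $h_P$ is a pole function at $P$.

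Let $x_1,x_2$ be the coordinates on $\mathbb P^1\times\mathbb P^1$. Let $N(Z)\in K'(x_1,x_2)[Z]$ be the norm of $Z-h$ under $\phi\times\phi$. It is monic of degree $n^2$, and $N(h)=0$. For every constant $z$,
$$\operatorname{div}N(z)=(\phi\times\phi)_*\operatorname{div}(z-h)\ \ge\ -2gn\,\Delta_{\mathbb P^1}-4g^2n\,(\{\infty\}\times\mathbb P^1).$$
By interpolation, the same bound holds for each nonzero coefficient of $N$. Therefore $(x_2-x_1)^{2gn}N(Z)$ is a polynomial, of degree at most $2gn+4g^2n$ in $x_1$ and at most $2gn$ in $x_2$.

Substituting $x_1=X$ and $x_2=X+T$ gives a polynomial over $K'$ that satisfies (1) and has degree at most $4ng(g+1)$ in $(X,T)$. Its norm from $K'$ to $K$ is the required locator.

**(b)** Treat the $m$ coefficients of $R_0$ as unknowns in $K(X)$, and let $R_i$ be the truncation of $R_0\rho^{-i}$ modulo $T^m$. The degree bounds impose $\sum e_i=m-1$ linear conditions. So there is a nonzero solution, and we clear denominators.

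Let $P=(x_0,y_0)$ be a point with $f(x_0)\ne0$ and $R_0(x_0,T)\neq0$. Put $t=x-x_0$ and
$$h_P=t^{-m}\sum_{i=0}^{n-1}R_i(x_0,t)\,(y/y_0)^i .$$
This function is nonzero, because $1,y,\dots,y^{n-1}$ are linearly independent over $C(x)$. It is regular wherever $x\ne x_0,\infty$.

Consider a point $(x_0,\zeta y_0)$ with $\zeta^n=1$ and $\zeta\ne1$. There $y/y_0=\zeta\rho(x_0,t)$, so the sum is congruent to $R_0\sum_i\zeta^i=0$ modulo $t^m$. Thus $h_P$ is regular at this point.

Above $\infty$, the $i$-th term of $h_P$ grows at most like $x^{\,id/n-e_i-1}$, and this exponent is negative. Hence $h_P$ is a pole function at $P$.

After substituting $(X,T,Z)=(x_0,t,h_P)$, the two polynomials in the resultant have the common root $V=y/y_0$. This gives (1). Finally $M\ne0$, because its coefficient of $Z^n$ is $\pm T^{mn}$ times a power of $f(X)$. ∎

## 3. Background on analytic curves

In §§3–5 we work over $C$. Closed discs with radius in $|C^\times|$ are identified with the type 2 points of the Berkovich projective line.

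A type 2 point $\eta\in Y^{\rm an}$ is an absolute value on $C(Y)$ with value group $|C^\times|$. Its residue field $E_\eta$ is the function field of a smooth projective curve $W_\eta$ over $k$, whose genus is called the genus of $\eta$. The points of $W_\eta(k)$ correspond to the tangent directions at $\eta$, compatibly with finite maps. All but finitely many directions lead into pairwise distinct components of $Y^{\rm an}\smallsetminus\{\eta\}$ that are open discs.

A *semistable vertex set* of a curve with marked points is a finite set of type 2 points whose complement is a disjoint union of open discs and finitely many open annuli, with the marked points in distinct discs. Its *skeleton* is the graph formed by these vertices, the axes of the annuli, and the rays to the marked points. We use three standard facts.

**(F1)** Semistable vertex sets correspond bijectively to semistable models. A finite map of curves extends to a finite map of semistable models if and only if the vertex set upstairs is the preimage of the one downstairs ([BPR, §4], [ABBR, Theorem 5.13]).

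**(F2)** Mark finitely many points of $\mathbb P^1$, and their preimages in $Y$. Any semistable vertex set of $\mathbb P^1$ can be enlarged so that its preimage is a semistable vertex set of $Y$ whose skeleton is the preimage of the skeleton ([ABBR, Theorem A and §4]).

**(F3)** A vertex of genus $0$ can be deleted from a semistable vertex set in either of the following cases ([BPR, Proposition 4.21]).

* It has valency $1$, and its neighbour is not a marked point. The skeleton then loses the corresponding edge.
* It has valency $2$, carries no loop, and its neighbours are not both marked points. The skeleton is then unchanged.

We also use the slope formula [BPR, §5]. For a nonzero rational function $h$, the function $\log|h|$ is harmonic away from the zeros and poles of $h$. If $|h|_\eta=1$, the outgoing slope of $-\log|h|$ in the direction $w\in W_\eta(k)$ is $\operatorname{ord}_w\bar h$. In particular, $|h|$ obeys the maximum principle: on a connected open set without poles, it attains a maximum only if it is constant.

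**Lemma 5.** *Let $U$ be a component of $Y^{\rm an}\smallsetminus\{\eta\}$, and let $w\in W_\eta(k)$ be a direction leading into $U$. Let $h\in C(Y)$ have no pole in $U$ and satisfy $|h|_\eta\le1$. Then $\bar h$ is regular at $w$. For every $P\in U(C)$, the value $h(P)$ is integral and reduces to $\bar h(w)$.*

*Proof.* The set $U\cup\{\eta\}$ is compact, so $|h|\le1$ on $U$ by the maximum principle. By the slope formula, $\bar h$ is regular at $w$. Lift $\bar h(w)$ to $c\in\mathcal O_C$. Then $|h-c|\le1$ on $U$, with strict inequality near $\eta$ in the direction $w$. By the maximum principle the inequality is strict on all of $U$. ∎

## 4. The key proposition

**Proposition 6.** *Let $\xi=D(a,|b|)$ with $a\in C$ and $b\in C^\times$, and let $\eta\in\phi^{-1}(\xi)$. Put $u=(x-a)/b$, and let $\bar u\in E_\eta$ be its reduction.*

(a) *If $\xi$ contains no point of $S$, then $W_\eta$ has genus $0$ and $\bar u$ has exactly one pole.*

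(b) *If $a\in S$ and $|b|$ is not critical at $a$, then $W_\eta$ has genus $0$ and $\bar u$ has exactly one pole and one zero.*

*Poles and zeros are counted without multiplicity.*

*Proof.* Write $E=E_\eta$ and $W=W_\eta$. The function $\bar u$ is nonconstant. We will show that infinitely many translations of $\bar u$ in case (a), or dilations in case (b), extend to automorphisms of $E$.

Call $w\in W(k)$ *good* if the following hold.

1. The component $U_w$ of $Y^{\rm an}\smallsetminus\{\eta\}$ in the direction $w$ is an open disc, no other direction leads into it, and it contains no pole of $x$.
2. The value $u_w:=\bar u(w)$ lies in $k^\times$, and the residue class of $\xi$ given by $u_w$ contains no point of $S$.
3. The ramification index of $\bar u$ at $w$ equals the inseparable degree of $E/k(\bar u)$.

All but finitely many $w$ are good. For each good $w$, choose $P_w\in U_w(C)$ and a pole function $h_w$ at $P_w$ satisfying (1). By Lemma 5, $u(P_w)$ reduces to $u_w$.

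*Step 1: the numbers $|h_w|_\eta$ take finitely many values.*

By (1), $h_w$ is a nonzero root of the polynomial
$$\sum_l\Bigl(\sum_jc_{jl}(x(P_w))\,(x-x(P_w))^j\Bigr)Z^l .$$
Condition 2 gives $|c_{jl}(x(P_w))|=|c_{jl}|_\xi$. So the coefficient of $Z^l$ has absolute value $\max_j|c_{jl}|_\xi|b|^j$ at $\eta$. Hence the polynomial is nonzero, and its Newton polygon does not depend on $w$. This proves the claim.

Pass to an infinite set of good $w$ on which $|h_w|_\eta=|\beta|$ for a fixed $\beta\in C^\times$. Let $z_w\in E^\times$ be the reduction of $h_w/\beta$.

*Step 2: $E$ is purely inseparable over $E_w:=k(\bar u,z_w)$.*

By Lemma 5, $z_w$ is regular outside $w$. The function $h_w$ vanishes at a pole of $x$, and this point lies outside $U_w$. So $z_w$ has a zero, again by Lemma 5. Thus $z_w$ is nonconstant, and $w$ is its only pole.

It follows that $w$ is the only place of $E$ above its restriction to $E_w$. Its ramification index in $E/E_w$ is therefore $[E:E_w]$.

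In each step of the tower $k(\bar u)\subseteq E_w\subseteq E$, the ramification index at $w$ is at least the inseparable degree. By condition 3, equality holds in both steps. So $[E:E_w]$ equals the inseparable degree of $E/E_w$, as claimed.

Since $k$ is perfect, $E_w$ is the field $E^e$ of $e$-th powers, where $e=[E:E_w]\le n$. Passing to an infinite subset, we may assume that $e$ does not depend on $w$.

*Step 3: the fields $E_w$ have generators satisfying a common equation.*

Scale $M(a+bX,\,bT,\,\beta Z)$ so that its largest coefficient has absolute value $1$. Let $\bar M\in k[X,T,Z]$ be its reduction, which is nonzero. Reducing (1) at $\eta$ gives
$$\bar M(u_w,\ \bar u-u_w,\ z_w)=0 .\tag{3}$$

In case (a), no nonzero $c_{jl}$ has a root in $\xi$. So the constant term of $c_{jl}(a+bX)$ is strictly larger in absolute value than its other coefficients. Hence $\bar M$ does not involve $X$. Put
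$$H(T,Z)=\bar M,\qquad t_w=\bar u-u_w,\qquad z'_w=z_w .$$

In case (b), the monomials of $\bar M$ are those maximizing $|m_{ijl}||b|^{i+j}|\beta|^l$. As $|b|$ is not critical, there are integers $(\alpha,\gamma)\ne(0,0)$ such that $\alpha(i+j)+\gamma l$ is the same for all of them.

We claim that $\alpha\ne0$. Otherwise $\bar M=Z^lJ(X,T)$ for some $J\neq 0$. Since $z_w\ne0$ and $\bar u$ is transcendental over $k$, (3) would give $J(u_w,T)=0$ for infinitely many values $u_w$. This is impossible.

So we can choose $\lambda_w\in k^\times$ with $\lambda_w^\alpha=1/u_w$. Put
$$H(T,Z)=\bar M(1,T,Z),\qquad t_w=\bar u/u_w-1,\qquad z'_w=\lambda_w^\gamma z_w .$$
Here $H\neq0$, because $j$ and $l$ determine $i$ for the monomials of $\bar M$.

In both cases, (3) now gives
$$H(t_w,z'_w)=0,\qquad k(t_w,z'_w)=E^e,$$
with a nonzero polynomial $H$ that does not depend on $w$. In case (b) this uses the weighted homogeneity of $\bar M$.

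*Step 4: automorphisms.*

For infinitely many $w$, the pair $(t_w,z'_w)$ is a zero of the same irreducible factor of $H$. It is then a generic point of the plane curve defined by that factor. Fix one such $w_0$. For every other such $w$, the assignment
$$(t_{w_0},z'_{w_0})\mapsto(t_w,z'_w)$$
defines a $k$-automorphism of $E^e$. By taking $e$-th roots, it extends to a $k$-automorphism of $E$. This automorphism sends $\bar u$ to $\bar u+u_{w_0}-u_w$ in case (a), and to $(u_{w_0}/u_w)\,\bar u$ in case (b).

The $u_w$ take infinitely many values. So an infinite group of automorphisms of $W$ acts on $\bar u$ by translations in case (a), and by dilations in case (b). A subgroup of finite index fixes every pole of $\bar u$, and in case (b) also every zero.

A curve with at least one marked point and infinitely many automorphisms fixing the marked points has genus $0$ and at most two marked points. This proves (b).

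In case (a) it remains to exclude two poles. If there were two, choose a coordinate $v$ on $W$ placing them at $0$ and $\infty$. Then $\bar u$ would be a nonconstant Laurent polynomial in $v$, with $\bar u(\lambda v)-\bar u(v)$ constant for infinitely many $\lambda\in k^\times$. Comparing a nonzero coefficient of $v^i$ with $i\ne0$ gives $\lambda^i=1$, a contradiction. ∎

## 5. Proof of Theorem 2

Mark $S\cup\{\infty\}$ on $\mathbb P^1$, and its preimage on $Y$. Let $\mathcal T$ be the tree spanned by $S\cup\{\infty\}$. Its type 2 points are the discs that meet $S$. The nonempty set $\Sigma$ lies on $\mathcal T$ and contains all its points of valency at least $3$. So $\Sigma$ is a semistable vertex set with skeleton $\mathcal T$.

By (F2) there is a semistable vertex set $\Sigma'\supseteq\Sigma$, with skeleton $\mathcal T'\supseteq\mathcal T$, such that $\phi^{-1}(\Sigma')$ is a semistable vertex set with skeleton $\phi^{-1}(\mathcal T')$. Choose such a $\Sigma'$ of minimal cardinality. We show that $\Sigma'=\Sigma$.

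Suppose that $\mathcal T'\ne\mathcal T$. Then $\mathcal T'$ has a leaf $\xi\in\Sigma'$ outside $\mathcal T$. The disc $\xi$ contains no point of $S$. Its only edge points in the direction $\bar u=\infty$ and ends at another point of $\Sigma'$.

By Proposition 6(a), every $\eta$ above $\xi$ has genus $0$ and has valency $1$ in $\phi^{-1}(\mathcal T')$. By (F3) we can delete $\xi$ and all these $\eta$, together with their edges. The new vertex set and skeleton upstairs are again the preimages of those downstairs. This contradicts minimality, so $\mathcal T'=\mathcal T$.

Now suppose that $\xi\in\Sigma'\smallsetminus\Sigma$. Then $\xi=D(a,r)$ with $a\in S$, where $r$ is neither critical at $a$ nor of the form $|a-a'|$ with $a'\in S$. So $\mathcal T$ has exactly two directions at $\xi$, namely $\bar u=0$ and $\bar u=\infty$.

By Proposition 6(b), every $\eta$ above $\xi$ has genus $0$ and valency $2$. Its two neighbours lie above the two neighbours of $\xi$. These are not both marked points, because $\Sigma\ne\emptyset$. By (F3) we can again delete $\xi$ and all these $\eta$, contradicting minimality.

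Thus $\phi^{-1}(\Sigma)$ is a semistable vertex set, and (F1) gives the theorem. ∎

## 6. Proof of Theorem 3

Let $\phi:\mathcal Y_C\to\mathcal X_C$ be as in Theorem 2, and let $\bar Y_k$ be the special fibre of $\mathcal Y_C$. Points in free classes of $\xi$ specialize to smooth points of $\mathcal X_C$ on the component $\xi$. Distinct free classes give distinct smooth points.

The closure of $A$ is therefore a relative Cartier divisor on $\mathcal X_C$. Let $\mathcal D$ be $2g+1$ times its pullback to $\mathcal Y_C$. Put $\mathcal L=\mathcal O(\mathcal D)$, and let $\bar{\mathcal L}$ be its restriction to $\bar Y_k$. On the component $\eta$ above $\xi$, the degree of $\bar{\mathcal L}$ is $(2g+1)|A_\xi|\,[E_\eta:k(\bar u)]$. Hence
$$2g+1\ \le\ \deg_\eta\bar{\mathcal L}\ <\ |B_\xi| .\tag{4}$$

*Step 1: $\mathcal L$ embeds $\mathcal Y_C$.*

Every subcurve $F\subseteq\bar Y_k$ satisfies $p_a(F)\le h^1(\mathcal O_F)\le g$. By (4), $\deg_F\bar{\mathcal L}\ge2p_a(F)+1$ for every $F$. By the curve embedding theorem [CFHR, Theorem 1.1], this condition implies that $\bar{\mathcal L}$ is very ample.

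Also $H^1(\bar Y_k,\bar{\mathcal L})=0$. Otherwise Serre duality would give a nonzero section of $\omega_{\bar Y_k}\otimes\bar{\mathcal L}^{-1}$. On its support $F$, this would be a generically nonzero section of $\omega_F\otimes\bar{\mathcal L}^{-1}$, which has negative degree.

By cohomology and base change, $\Lambda_C:=H^0(\mathcal Y_C,\mathcal L)$ is a finite free $\mathcal O_C$-module with reduction $H^0(\bar Y_k,\bar{\mathcal L})$. It defines a closed immersion $\mathcal Y_C\hookrightarrow\mathbb P(\Lambda_C)$.

*Step 2: $\Lambda_C=\Lambda\otimes\mathcal O_C$.*

Each $P\in\phi^{-1}(B)$ extends to a section of $\mathcal Y_C$ disjoint from $\mathcal D$. Evaluation at these points gives a map
$$\mathrm{ev}:\Lambda_C\to\mathcal O_C^{\,\phi^{-1}(B)} .$$

Let $c\in B_\xi$, with specialization $\bar c$. The pullback of the section through $c$ is a relative Cartier divisor on $\mathcal Y_C$. It meets every component above $\xi$ in a point over $\bar c$. By flatness, that point is the specialization of a point of $\phi^{-1}(c)$.

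So each component above $\xi$ contains at least $|B_\xi|$ distinct specializations of points of $\phi^{-1}(B)$. By (4), a section of $\bar{\mathcal L}$ vanishing at all these specializations is zero. Thus $\mathrm{ev}$ is injective modulo the maximal ideal. It follows that
$$\Lambda_C=\{h\in H^0(Y_C,\mathcal O(D)):\ \mathrm{ev}(h)\text{ is integral}\}.$$

The divisor $D$ and the evaluation map are defined over $L$. Evaluation identifies $\Lambda$ with a saturated submodule of $\mathcal O_L^{\,\phi^{-1}(B)}$, and such a submodule is a direct summand. Therefore $\Lambda$ is a lattice and $\Lambda\otimes\mathcal O_C=\Lambda_C$.

*Step 3: descent.*

The flat scheme $\mathcal Y_C$ is the closure of $Y_C$ in $\mathbb P(\Lambda_C)$. Schematic closure commutes with the flat base change $\mathcal O_L\to\mathcal O_C$. So $\mathcal Y\otimes\mathcal O_C=\mathcal Y_C$, and $\mathcal Y$ is semistable.

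Since $\bar Y_k$ is reduced and $\mathcal D$ has no vertical component, we also have
$$\Lambda_C=\{h\in H^0(Y_C,\mathcal O(D)):\ |h|_\eta\le1\text{ for all }\eta\in\phi^{-1}(\Sigma)\}.$$
Both $D$ and $\Sigma$ are Galois-stable. Hence $\Lambda$ is $\Gamma$-stable. The resulting semilinear action on $\mathbb P(\Lambda)$ restricts to the natural action on $Y_L$, so it preserves the closure $\mathcal Y$. ∎

**The superelliptic case.** For $y^n=f(x)$, take $M$ from Theorem 1(b) and include the roots of $f$ in $S$. Then, for every $n$ and $p$, one may take for $L$ the Galois closure of
$$K\bigl(\mu_n,\ c,\ f(c)^{1/n}\ :\ c\in B\bigr).$$

## 7. Proof of Corollary 4

The ratio of two linearly independent regular differentials gives a map $\phi$ over $K$ with $n\le2g-2$. Take $M$ from Theorem 1(a). Its total degree $\theta$ is bounded by a polynomial in $g$. Let $S$ consist of $0$, $1$ and the roots of the nonzero $c_{jl}$, so that $|S|\le2+\theta(\theta+1)^2$.

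For $a\in S$, let $\mathcal R_a\subset\bar K^\times$ consist of

* the differences $a'-a$ with $a'\in S\smallsetminus\{a\}$, and
* all solutions $b$ of (2), for all triples of nonzero terms of $M(a+X,T,Z)$ with $\delta\ne0$.

There are at most $(\theta+1)^9$ such triples, and $|\delta|\le\theta^2$. Put $N=|S|+(2g+1)n+2$ and
$$\mathcal P=\phi^{-1}\bigl\{a+\zeta b:\ a\in S,\ b\in\mathcal R_a,\ \zeta\in\mu_N\cup\mu_{N+1}\bigr\}.$$
This set is Galois-stable, and its cardinality is bounded by a polynomial in $g$.

Let $K'$ be the completion of $K(\mathcal P)$ at a place above $p$, and extend this place to $\bar K$. Every $\xi\in\Sigma$ has the form $D(a,|b|)$ with $b\in\mathcal R_a$. One of $N$ and $N+1$ is prime to $p$, so the points $a+\zeta b$ occupy at least $N$ residue classes of $\xi$. At least $(2g+1)n+2$ of these classes are free.

Use one such point for $A_\xi$, and points from $(2g+1)n+1$ other free classes for $B_\xi$. These points and all their preimages are $K'$-rational. Theorem 3, applied over $K'$ with $L=K'$, shows that $Y_{K'}$ has a semistable model. ∎

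## 8. An illustration

The smallest case can be checked by hand. Let $n=2$, and let $f$ be a monic separable cubic. In Theorem 1(b) we have $m=2$, and we can take $R_0=2f+f'T$ and $R_1=2f$. Factors not involving $Z$ can always be removed from a locator. Doing so leaves
$$M=T^2Z^2-(4f+2f'T)Z-4fT+(f'^2-2ff''),$$
where $f$ and its derivatives are evaluated at $X$. The last term is minus the $3$-division polynomial.

For $f=X^3+1$ this becomes
$$M=T^2Z^2-(4+4X^3+6X^2T)Z-4T-4X^3T-3X^4-12X,$$
so $0\in S$. Let $p=2$ and $r=s=|2|^{2/3}$. The maximal terms are $T^2Z^2$, $4Z$, $4T$, $3X^4$ and $12X$. Their points $(2,2)$, $(0,1)$, $(1,0)$, $(4,0)$ are not collinear.

Hence the disc $|x|\le|2|^{2/3}$ belongs to $\Sigma$, although it contains no branch point. It is indeed the disc that carries the genus: substituting $x=4^{1/3}u$ and $y=1+2v$ gives the good reduction $v^2+v=u^3$.
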